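\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Closed manifolds with equal wave invariants\\ and different spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed connected manifold of dimension at least two. We construct two smooth Riemannian metrics on $M$ whose wave traces differ by a smooth function and whose Laplacians are not isospectral. This answers a question of Guillemin and Hezari, \cite{GH}. The eigenvalues of the two metrics satisfy $|\lambda_j-\lambda'_j|\leq C\exp\bigl(-\omega(\sqrt{\lambda_j})\bigr)$, where $\omega$ is any prescribed weight such that $\int_1^\infty\omega(t)t^{-2}\,dt$ converges. We also prove that this rate is optimal. If the integral diverges then the same estimate forces isospectrality, provided that the dimension is odd or that the heat invariants agree, as they do in our examples.
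\end{abstract}

\section{Introduction}
Let $(M,g)$ be a closed Riemannian manifold, let $\Delta_g$ be its Laplacian and let $\lambda_0\leq\lambda_1\leq\ldots$ be the eigenvalues of $\Delta_g$. The wave trace
$$\Tr e^{-it\sqrt{\Delta_g}}=\sum_j e^{-it\sqrt{\lambda_j}}$$
is a distribution on $\R$ which can be singular only where $|t|$ is zero or the length of a closed geodesic, see \cite{DG}. The wave invariants are the coefficients of these singularities. They are the main source of positive results on the inverse spectral problem, see the survey \cite{Z2}. It is therefore natural to ask whether they carry all the information in the spectrum. Guillemin and Hezari, \cite[Section 1.1]{GH}, asked whether there exist compact Riemannian manifolds $(M,g)$ and $(M',g')$ which are not isospectral although
\begin{equation}\label{question}
\Tr e^{-it\sqrt{\Delta_g}}-\Tr e^{-it\sqrt{\Delta_{g'}}}\in C^\infty(\R).
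\end{equation}

We show that such a pair of metrics exists on every closed connected manifold of dimension $n\geq2$, see Corollary \ref{wave}. This follows from a comparison of individual eigenvalues. Let $\omega$ be a weight in the sense of Section \ref{notation}, and suppose that
\begin{equation}\label{conv}
\int_1^\infty\frac{\omega(t)}{t^2}\,dt<\infty.
\end{equation}
In Theorem \ref{main} we produce two metrics which have the same heat invariants, are not isospectral, and satisfy
\begin{equation}\label{close}
|\lambda_j-\lambda'_j|\leq Ce^{-\omega(\sqrt{\lambda_j})}\qquad(j\geq0).
\end{equation}
Condition \eqref{conv} cannot be relaxed. In Theorem \ref{rigid} we prove that if it fails then \eqref{close} implies isospectrality, whenever the dimension is odd or the heat invariants agree. For example, in odd dimension two different spectra may be as close as $\exp\bigl(-\sqrt\lambda/(\log\lambda)^\beta\bigr)$ if $\beta>1$, but not if $\beta=1$.

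Two analogs of \eqref{question} are known. The first is for plane domains. The two Penrose--Lifshits mushrooms, which differ by the reflection of a bump on the boundary, have the same wave invariants, see \cite{Z2}. Fulling and Kuchment, \cite{FK}, confirmed Zelditch's conjecture that in general they are not isospectral. This example rests on two pieces of the boundary which no billiard trajectory joins, whereas any two points of a closed connected manifold are joined by a geodesic. The second analog is for semiclassical Schr\"odinger operators on the line. Colin de Verdi\`ere, \cite{CdV}, reflected a bump inside a potential well to obtain two spectra which agree modulo $O(h^\infty)$ in bounded energy intervals, and it was proved in \cite{GH} that these spectra are different. We know of no earlier example on a closed manifold. The idea of reflecting a bump comes from these works, and so does the use of the first variation of a low eigenvalue to separate the two spectra.

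Let us outline the construction. We equip $M$ with a metric containing a round tube with two identical necks. Between the necks lies a product region, which we call the plateau. We put a small ripple on the plateau, either on the right or, reflected, on the left. Outside a ball containing the tube the metric is arbitrary. On the tube, an eigenfunction with a large eigenvalue decomposes into spherical harmonics, and the modes are of two kinds. A mode of large angular momentum is exponentially small in both necks. We cut it there and reflect the middle part. A mode of small angular momentum crosses the plateau at high speed and is hardly reflected by the ripple. Its transfer matrix is then almost the same for the two ripples, so we continue it across the other ripple. Neither operation changes the eigenfunction away from the tube, and for this reason the way in which the rest of $M$ couples the modes plays no role. The outcome is an approximate transplantation of eigenfunctions from one metric to the other.

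The rate in \eqref{close} is dictated by the reflection from the ripple. The smallness of such a reflection is a form of the classical adiabatic invariance of the harmonic oscillator, see \cite{Li}. We need a uniform estimate in an arbitrary non-quasi-analytic class. We obtain it by solving the Riccati equation in a weighted Wiener algebra, with a frequency cutoff of the kind familiar from averaging theory.

As for Theorem \ref{rigid}, Aldana and Perez, \cite{AP}, showed that the spectra of two closed manifolds of odd dimension cannot differ in just one eigenvalue. Pujahari and Satpathy, \cite{PS}, excluded finitely many exceptions for compact quotients of a symmetric space of non-positive curvature. Like these authors we use the heat trace, and we combine it with the Denjoy--Carleman theorem.

Sections \ref{notation} and \ref{metrics} contain the notation, the definition of the two metrics and the proof that they are not isospectral. The estimates for a single mode are given in Section \ref{ode}. They are assembled in Section \ref{comparison}, where the main result is proved. Section \ref{sharp} deals with weights which violate \eqref{conv}.

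\section{General notation}\label{notation}
Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n$. The Laplacian is non-negative, and its eigenvalues are repeated according to their multiplicities. We use two classical facts, see \cite{Ch}. By Weyl's law, the number of eigenvalues up to $\Lambda$ is asymptotic to a positive multiple of $\Lambda^{n/2}$. Also,
\begin{equation}\label{heat}
\sum_j e^{-t\lambda_j}\sim t^{-n/2}\sum_{p\geq0}a_p(g)t^p\qquad(t\to0^+),
\end{equation}
where the heat invariants $a_p(g)$ are integrals over $M$ of local isometry invariants of $g$.

A \emph{weight} is a continuous increasing concave function $\omega:[0,\infty)\to[0,\infty)$ such that $\omega(0)=0$, such that $\omega(t)/\log t\to\infty$ as $t\to\infty$, and such that $s\mapsto\omega(e^s)$ is convex. We call $\omega$ \emph{convergent} if \eqref{conv} holds and \emph{divergent} otherwise. Examples are $t^\alpha$ with $0<\alpha\leq1$, and $t/\bigl(\log(t_0+t)\bigr)^\beta$ with $\beta>0$ and $t_0$ large. By concavity,
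\begin{equation}\label{concave}
\omega(s+t)\leq\omega(s)+\omega(t),\qquad\omega(\theta t)\geq\theta\omega(t)\quad(0\leq\theta\leq1).
\end{equation}
In particular $\omega(t)/t$ is non-increasing, so a convergent weight is $o(t)$. We say that two closed Riemannian manifolds are \emph{$\omega$-close} if their eigenvalues satisfy \eqref{close} for some $C$.

Until the end of Section \ref{comparison} we fix a convergent weight $\omega$. Let $\A$ be the space of $2\pi$-periodic functions $f(x)=\sum_{l\in\Z}\widehat f(l)e^{ilx}$ such that
$$\|f\|_\A=\sum_{l\in\Z}|\widehat f(l)|\,e^{4\omega(|l|)}<\infty.$$
By \eqref{concave}, $\A$ is a Banach algebra whose unit has norm $1$. Its elements are smooth, $\sup|f|\leq\|f\|_\A$ and $\sup|f'|\leq C\|f\|_\A$. A function with compact support in $(-\pi,\pi)$ is said to lie in $\A$ if its periodic extension does. The next lemma is a form of Ingham's theorem, \cite{In}. We recall the usual proof.

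\begin{lem}\label{bump}
Every open subinterval of $(-\pi,\pi)$ contains the support of a non-negative function $\psi\in\A$ whose integral is $1$.
\end{lem}
\begin{proof}
For $j\geq1$ define $t_j$ by $5\omega(t_j)=j$. Then
$$\sum_j\frac1{t_j}=\int_{t_1}^\infty\frac{\#\{j\mid t_j\leq t\}}{t^2}\,dt\leq5\int_{t_1}^\infty\frac{\omega(t)}{t^2}\,dt<\infty.$$
Consider the convolution of the uniform probability measures on $[-e/t_j,e/t_j]$ for all $j\geq j_0$. Its support is as short as we wish if $j_0$ is large. Its Fourier transform at $\xi$ is a product of factors of modulus at most $1$, and the factors with $t_j\leq|\xi|$ have modulus at most $1/e$. Hence the Fourier transform is bounded by $e^{j_0-5\omega(|\xi|)}$. Thus the measure has a density in $\A$, and we take for $\psi$ a translate of this density.
\end{proof}

\section{Metrics}\label{metrics}
\subsection{A tube with two necks}
Let $M$ be a closed connected manifold of dimension $n\geq2$. Let $(S,g_S)$ be the unit sphere of dimension $n-1$. Fix a real orthonormal basis $Y_0,Y_1,\ldots$ of eigenfunctions on $S$, with eigenvalues $0=\mu_0<\mu_1\leq\mu_2\leq\ldots$. Recall that $\mu_1=n-1\geq1$. To a positive function $\rho$ of a real variable $x$ we attach the metric
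$$g_\rho=\rho(x)^{n-1}dx^2+\rho(x)\,g_S.$$
Its Dirichlet form and its squared $L^2$ norm are
\begin{equation}\label{forms}
\iint\bigl(|\partial_xu|^2+\rho^{n-2}|\nabla_Su|^2\bigr)\,dx\,dS,\qquad\iint\rho^{n-1}|u|^2\,dx\,dS.
\end{equation}

Fix a smooth even function $\rho_0:\R\to[\frac14,1]$ such that
$$\rho_0(x)=1\ \text{ if }|x|\leq1\text{ or }|x|\geq4,\qquad\rho_0(x)=\tfrac14\ \text{ if }2\leq|x|\leq3.$$
The plateau is the region $|x|\leq1$, and the necks are the two components of the region $2\leq|x|\leq3$. Close the end of $\bigl([-5,\infty)\times S,g_{\rho_0}\bigr)$ smoothly by an $O(n)$ invariant cap. For $s\geq0$ let $B_s$ be the union of the cap and $[-5,s]\times S$. It is diffeomorphic to a closed ball.

Let $\lambda_*$ be the minimum of $1$, the first Dirichlet eigenvalue of $B_0$ and the first non-zero Neumann eigenvalue of $B_0$. Fix $\ell>4$ such that
\begin{equation}\label{long}
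\Bigl(\frac{2\pi}{\ell-4}\Bigr)^2<\lambda_*.
\end{equation}
Embed $B_\ell$ in $M$ and extend its metric in any way to a smooth metric $g_0$ on $M$. We refer to $[-5,\ell]\times S$ as the tube. On the tube we expand a function $u$ on $M$ as
$$u=\sum_{m\geq0}u_m(x)Y_m.$$

\subsection{The two perturbations}
A \emph{ripple} is a real function $\varphi$ with compact support in $(-\half,\half)$ such that $\varphi\in\A$ and $\|\varphi\|_\A\leq\frac1{30n}$. Given a ripple, put
$$\rho_\pm(x)=\rho_0(x)+\varphi(\pm x).$$
Let $g_\pm$ be the metric on $M$ which equals $g_{\rho_\pm}$ on the tube and $g_0$ elsewhere. Denote its Laplacian by $\Delta_\pm$ and its eigenvalues by $\lambda^\pm_j$. Define
$$L^\pm_{\lambda,m}=-\frac{d^2}{dx^2}+\mu_m\rho_\pm^{n-2}-\lambda\rho_\pm^{n-1}.$$

\begin{lem}\label{basic}
For every ripple the following hold.\\
(1) On the tube, $\bigl((\Delta_\pm-\lambda)u\bigr)_m=\rho_\pm^{1-n}L^\pm_{\lambda,m}u_m$.\\
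(2) The metrics $g_+$ and $g_-$ have the same heat invariants.
\end{lem}
\begin{proof}
(1) follows from \eqref{forms}. The map $x\mapsto-x$ carries the restriction of $g_+$ to $[-4,4]\times S$ to that of $g_-$, and the two metrics coincide on the complement of this set. Since the heat invariants are integrals of local invariants, (2) follows.
\end{proof}

\subsection{A low eigenvalue}
\begin{lem}\label{different}
There exists a ripple for which $g_+$ and $g_-$ are not isospectral.
\end{lem}
\begin{proof}
Let $F$ be the function which equals $\sin\bigl(2\pi(x-4)/(\ell-4)\bigr)$ on $[4,\ell]\times S$ and vanishes elsewhere. It has mean zero, and by \eqref{long} its Rayleigh quotient for $g_0$ is less than $\lambda_*$. Hence $g_0$ has an eigenvalue $0<\lambda<\lambda_*$ whose eigenspace is not orthogonal to $F$. Let $u^1,\ldots,u^r$ be a real orthonormal basis of this eigenspace. Since $F$ depends only on $x$, not all the functions $u^i_0$ vanish. For $|x|<\half$ define
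$$D(x)=\sum_{i=1}^r\sum_{m\geq0}\bigl((n-2)\mu_m-(n-1)\lambda\bigr)\,u^i_m(x)^2.$$
We claim that $D$ is not even.

We begin with $m=0$. The average of $u^i$ over $O(n)$ is an invariant solution of $\Delta_{g_0}y=\lambda y$ on $B_\ell$, and it equals $u^i_0Y_0$ on the tube. If an invariant solution or its derivative vanishes at $x=0$, then the solution vanishes on $B_0$, because $\lambda$ is neither a Dirichlet nor a Neumann eigenvalue of $B_0$. By uniqueness for ordinary differential equations it then vanishes on $B_\ell$. Consequently the invariant solutions form a one dimensional space, and on the plateau a generator has the form
$$\alpha\cos(\sqrt\lambda\,x)+\beta\sin(\sqrt\lambda\,x),\qquad\alpha\beta\neq0.$$
So the terms with $m=0$ contribute $b_0\sin(2\sqrt\lambda\,x)$ to the odd part of $D$, where $b_0\neq0$.

For $m\geq1$ put $\kappa_m=\sqrt{\mu_m-\lambda}\geq\kappa_1>0$. On the plateau $u^i_m=c_+e^{\kappa_mx}+c_-e^{-\kappa_mx}$. The odd part of its square is $(c_+^2-c_-^2)\sinh(2\kappa_mx)$, and
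$$\int_{-1}^1(u^i_m)^2\,dx\geq\Bigl(\frac{\sinh2\kappa_m}{\kappa_m}-2\Bigr)(c_+^2+c_-^2)\geq C^{-1}e^{\kappa_m}(c_+^2+c_-^2),$$
with $C$ independent of $m$. Since $\sum_m\mu_m\int_{-1}^1(u^i_m)^2\,dx$ is finite, the odd part of $D$ is
$$b_0\sin(2\sqrt\lambda\,x)+\sum_{m\geq1}b_m\sinh(2\kappa_mx),\qquad\text{where }\sum_{m\geq1}|b_m|e^{\kappa_m}<\infty.$$
This function is holomorphic in the strip $|\operatorname{Re}x|<\half$. On the imaginary axis the series is bounded and the first term is not. Hence the function does not vanish identically on $(-\half,\half)$, as claimed.

By Lemma \ref{bump} there exists a real $\psi\in\A$ with compact support in $(-\half,\half)$ such that
\begin{equation}\label{asym}
\int\psi(x)D(x)\,dx\neq\int\psi(-x)D(x)\,dx.
\end{equation}
Take $\varphi=\epsilon\psi$. This is a ripple if $\epsilon$ is small. Let $J$ be the set of the $r$ indices at which $\lambda$ occurs in the spectrum of $g_0$. The two forms in \eqref{forms} depend polynomially on $\epsilon$. By first order perturbation theory, see Chapter VII of \cite{Ka}, $\sum_{j\in J}\lambda^\pm_j$ is differentiable at $\epsilon=0$. Its derivative is the trace, on the eigenspace, of the derivative of the first form minus $\lambda$ times the derivative of the second. That is,
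$$\sum_{j\in J}\lambda^\pm_j=r\lambda+\epsilon\int\psi(\pm x)D(x)\,dx+o(\epsilon).$$
By \eqref{asym} the two sums are different for all small $\epsilon>0$.
\end{proof}

\section{Estimates for a single mode}\label{ode}
In this section all constants, including the implied ones, depend only on $\omega$.

\subsection{The plateau}
Let $k\geq1$. Let $q\in\A$ be a real function with compact support in $(-\half,\half)$ such that $\|q\|_\A\leq\frac18$. On $[-1,1]$ consider the equation
\begin{equation}\label{hill}
u''+k^2(1+q)u=f.
\end{equation}
Let $U$ be the column vector with entries $u$ and $u'/k$. Let $\Phi(x,y)$ be the matrix such that $U(x)=\Phi(x,y)U(y)$ for all solutions with $f=0$. It is real and has determinant $1$. Put $\Phi_q=\Phi(\half,-\half)$ and $\check q(x)=q(-x)$.

\begin{lem}\label{plateau}
(1) Every solution of \eqref{hill} satisfies
$$\sup_{[-1,1]}|U|\leq C\bigl(\|u\|_{L^2(-1,-1/2)}+k^{-1}\|f\|_{L^2(-1,1)}\bigr).$$
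(2) $\|\Phi_q-\Phi_{\check q}\|\leq Cke^{-4\omega(k)}$.
\end{lem}
\begin{proof}
If $f=0$ then $E=(1+q)|u|^2+|u'/k|^2$ satisfies $|E'|=|q'|\,|u|^2\leq CE$. Hence $\|\Phi(x,y)\|\leq C$ for all $x,y\in[-1,1]$. For general $f$,
\begin{equation}\label{duhamel}
U(x)=\Phi(x,-\half)U(-\half)+\frac1k\int_{-1/2}^x\Phi(x,y)\binom0{f(y)}\,dy.
\end{equation}
On $[-1,-\half]$ the first entry of the first term is the combination of $\cos k(x+\half)$ and $\sin k(x+\half)$ whose coefficients are the entries of $U(-\half)$. Its squared $L^2$ norm on this interval is at least
$$\Bigl(\frac14-\frac{|\sin(k/2)|}{2k}\Bigr)|U(-\half)|^2\geq C^{-1}|U(-\half)|^2.$$
This bounds $|U(-\half)|$ by the right hand side of (1), and \eqref{duhamel} now gives (1).

We turn to (2). Put $\epsilon=ke^{-4\omega(k)}$, which is bounded for $k\geq1$. The substitution $x\mapsto-x$ shows that $\Phi_{\check q}$ is the conjugate of $\Phi_q^{-1}$ by $\operatorname{diag}(1,-1)$. Thus
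$$\Phi_q=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad\Phi_{\check q}=\begin{pmatrix}d&b\\c&a\end{pmatrix},$$
and we have to prove that $a-d=O(\epsilon)$.

We first solve the Riccati equation approximately. Let $\Pi$ be the projection of $\A$ on the frequencies $|l|\leq k$. Let $G$ be the operator which multiplies $e^{ilx}$ by $(2+l/k)^{-1}$ if $|l|\leq k$ and by $0$ otherwise. Its norm on $\A$ is at most $1$. Hence $w\mapsto G(q-w^2)$ maps the ball $\|w\|_\A\leq\frac14$ to itself, with Lipschitz constant at most $\frac12$. Its fixed point $w$ satisfies $2w+w'/(ik)=\Pi(q-w^2)$. Equivalently,
\begin{equation}\label{riccati}
(1+w)^2+\frac{w'}{ik}=1+q-R,\qquad R=(1-\Pi)(q-w^2).
\end{equation}
Since $\|q-w^2\|_\A\leq1$, we have $\sup|R|\leq e^{-4\omega(k)}=\epsilon/k$.

Next we show that
\begin{equation}\label{ends}
w(\pm\half)=O(\epsilon).
\end{equation}
The function $z=w/(2+w)$ lies in $\A$, and $\|z\|_\A\leq\frac17$. On $[\half,1]$ we have $q=0$, so \eqref{riccati} gives
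$$z'=-2ikz-\frac{2ikR}{(2+w)^2}.$$
Therefore $z(x)=\gamma e^{-2ikx}+O(\epsilon)$ on this interval, for some constant $\gamma$. Let $\psi$ be a function given by Lemma \ref{bump} for $(\half,1)$, chosen independently of $k$ and $q$. Let $l$ be an integer such that $|l-2k|\leq\half$. Then $l\geq k$ and
$$\Bigl|\int_{1/2}^1\psi z\,e^{ilx}\,dx\Bigr|\leq2\pi\|\psi z\|_\A\,e^{-4\omega(l)}=O(\epsilon),\qquad
\operatorname{Re}\int_{1/2}^1\psi\,e^{i(l-2k)x}\,dx\geq\cos\half.$$
It follows that $\gamma=O(\epsilon)$. Hence $z(\half)$ and $w(\half)$ are $O(\epsilon)$. The same argument on $[-1,-\half]$ completes the proof of \eqref{ends}.

Finally, let
$$u(x)=\exp\Bigl(ik\int_{-1/2}^x\bigl(1+w(y)\bigr)\,dy\Bigr).$$
Then $u'/k=i(1+w)u$, and by \eqref{riccati} the function $u$ solves \eqref{hill} with $f=k^2Ru$. Since $k\sup|R|\leq\epsilon\leq C$, Gr\"onwall's inequality applied to \eqref{duhamel} shows that $|U|\leq C$. Using \eqref{duhamel} once more we get $U(\half)=\Phi_qU(-\half)+O(\epsilon)$. In view of \eqref{ends} this reads
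$$u(\half)\binom1i=\binom{a+ib}{c+id}+O(\epsilon).$$
Hence $c+id-i(a+ib)=O(\epsilon)$. The imaginary part of the left hand side is $d-a$.
\end{proof}

\subsection{The necks}
\begin{lem}\label{neck}
Let $\kappa\geq1$ and suppose that $-u''+\kappa^2u=f$ on $[2,3]$. Then
$$\|u\|_{H^1(9/4,\,11/4)}\leq C\bigl(e^{-\kappa/5}\|u\|_{L^2(2,3)}+\kappa^{-1}\|f\|_{L^2(2,3)}\bigr).$$
\end{lem}
\begin{proof}
Extend $f$ by zero and let $v$ be its convolution with $(2\kappa)^{-1}e^{-\kappa|x|}$. By Young's inequality, $\|v\|_{H^1(\R)}\leq2\kappa^{-1}\|f\|_{L^2(2,3)}$. On $[2,3]$,
$$u-v=c_1e^{-\kappa(x-2)}+c_2e^{-\kappa(3-x)}.$$
In $L^2(2,3)$ both exponentials have squared norm $(1-e^{-2\kappa})/(2\kappa)$, and the cosine of the angle between them is $\kappa/\sinh\kappa\leq1/\sinh1<1$. Thus $|c_1|+|c_2|\leq C\kappa^{1/2}\|u-v\|_{L^2(2,3)}$, and so
$$\|u-v\|_{H^1(9/4,\,11/4)}\leq C\kappa^{3/2}e^{-\kappa/4}\|u-v\|_{L^2(2,3)}.$$
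Together with the bound on $v$ this proves the lemma.
\end{proof}

\section{Comparison of the two spectra}\label{comparison}
\subsection{An approximate transplantation}
Fix a ripple. In this section constants may depend on $\omega$ and on the metrics, but not on the eigenvalues or on the mode $m$. The $L^2$ norms of $g_+$ and $g_-$ are equivalent, and on the tube both are equivalent to the norm of the measure $dx\,dS$. We write $\|\cdot\|$ for either of them. The norm of a function of $x$ is taken in $L^2(-4,4)$ unless another interval is indicated. For $\Lambda>0$ let $V_\Lambda$ be the span of the eigenfunctions of $\Delta_+$ whose eigenvalues lie in $[\Lambda,\Lambda+1]$.

\begin{lem}\label{transplant}
For all sufficiently large $\Lambda$ there exists a linear map $T:V_\Lambda\to C^\infty(M)$ with the following properties.\\
(1) If $u\in V_\Lambda$ and $\Delta_+u=\lambda u$ then $\|(\Delta_--\lambda)Tu\|\leq Ce^{-2\omega(\sqrt\Lambda)}\|u\|$.\\
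(2) $\|u\|\leq C\|Tu\|$ for all $u\in V_\Lambda$.\\
The same holds with $g_+$ and $g_-$ interchanged.
\end{lem}
\begin{proof}
The last assertion follows from the others, since $\varphi(-x)$ is also a ripple. Call $m$ \emph{passing} if $\mu_m\leq\Lambda/2$ and \emph{trapped} otherwise. Let $\lambda\in[\Lambda,\Lambda+1]$.

If $m$ is passing, put $k=\sqrt{\lambda-\mu_m}$. Then $\sqrt{\Lambda/2}\leq k\leq\sqrt{\Lambda+1}$, and we have $\lambda\leq2k^2$ and $\mu_m\leq k^2$. On the plateau
$$-L^+_{\lambda,m}=\frac{d^2}{dx^2}+k^2(1+q),\qquad-L^-_{\lambda,m}=\frac{d^2}{dx^2}+k^2(1+\check q),$$
where
$$q=\frac\lambda{k^2}\bigl((1+\varphi)^{n-1}-1\bigr)-\frac{\mu_m}{k^2}\bigl((1+\varphi)^{n-2}-1\bigr).$$
Since $\|q\|_\A\leq3(e^{1/30}-1)<\frac18$, Lemma \ref{plateau} applies. If $m$ is trapped then on both necks
\begin{equation}\label{kappa}
L^\pm_{\lambda,m}=-\frac{d^2}{dx^2}+\kappa^2,\qquad\kappa^2=4^{2-n}\Bigl(\mu_m-\frac\lambda4\Bigr)\geq4^{1-n}(\Lambda-1).
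\end{equation}
Thus Lemma \ref{neck} applies to each neck.

We define $T$ on each eigenspace and extend it linearly. Suppose that $\Delta_+u=\lambda u$, so that $L^+_{\lambda,m}u_m=0$ for all $m$. Outside $[-3,3]\times S$ we set $Tu=u$. On the tube we define $Tu$ one mode at a time.

Let $m$ be passing. Let $v$ be the solution of $L^-_{\lambda,m}v=0$ on $[-1,1]$ which agrees with $u_m$ on $[-1,-\half]$, and put $h=v-u_m$. Fix a smooth function $\chi_1$ which equals $1$ on $[-1,\half]$ and vanishes near $1$. Define
$$(Tu)_m=u_m+\chi_1h\ \text{ on }[-1,1],\qquad(Tu)_m=u_m\ \text{ elsewhere}.$$
Then $L^-_{\lambda,m}(Tu)_m$ vanishes outside $[\half,1]$, and on this interval it equals $-\chi_1''h-2\chi_1'h'$. There $h''+k^2h=0$, so $|h|^2+|h'/k|^2$ is constant. The vector $(h,h'/k)$ at $\half$ is the image under $\Phi_{\check q}-\Phi_q$ of the vector $(u_m,u_m'/k)$ at $-\half$. Both parts of Lemma \ref{plateau} therefore give
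\begin{equation}\label{res1}
\|L^-_{\lambda,m}(Tu)_m\|\leq Ck^2e^{-4\omega(k)}\|u_m\|\leq Ce^{-2\omega(\sqrt\Lambda)}\|u_m\|.
\end{equation}
In the last step we used $4\omega(k)\geq2\sqrt2\,\omega(\sqrt\Lambda)$, which follows from \eqref{concave}.

Let $m$ be trapped. Fix a smooth even function $\chi_2$ which equals $1$ for $|x|\leq\frac94$ and vanishes for $|x|\geq\frac{11}4$. Define
\begin{equation}\label{flip}
(Tu)_m(x)=\bigl(1-\chi_2(x)\bigr)u_m(x)+\chi_2(x)u_m(-x).
\end{equation}
The operator $L^-_{\lambda,m}$ annihilates $u_m(-x)$ on $[-4,4]$, and it annihilates $u_m(x)$ for $|x|\geq\half$. Hence only terms containing derivatives of $\chi_2$ remain in $L^-_{\lambda,m}(Tu)_m$. By Lemma \ref{neck},
\begin{equation}\label{res2}
\|L^-_{\lambda,m}(Tu)_m\|\leq Ce^{-\kappa/5}\|u_m\|\leq Ce^{-2\omega(\sqrt\Lambda)}\|u_m\|.
\end{equation}
Here we used \eqref{kappa} and $\omega(t)=o(t)$.

If \eqref{flip} is applied to all the modes, it defines a smooth function on $M$. Since only finitely many modes are passing, $Tu$ is smooth as well. Squaring \eqref{res1} and \eqref{res2}, summing over $m$ and using the first part of Lemma \ref{basic}, we obtain (1).

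Now let $u$ be any element of $V_\Lambda$ and put $f_m=L^+_{\Lambda,m}u_m$. Since $\|(\Delta_+-\Lambda)u\|\leq C\|u\|$, we have $\sum_m\|f_m\|^2\leq C\|u\|^2$. Note that the division into passing and trapped modes is the same for all the eigenspaces in $V_\Lambda$. So if $m$ is passing then $(Tu)_m=u_m$ outside $(-\half,1)$, and the first part of Lemma \ref{plateau}, with $\lambda=\Lambda$, yields
$$\|u_m\|\leq C\bigl(\|(Tu)_m\|+\Lambda^{-1/2}\|f_m\|\bigr).$$
If $m$ is trapped then $(Tu)_m(x)$ equals $u_m(-x)$ for $|x|\leq\frac94$ and $u_m(x)$ for $|x|\geq\frac{11}4$. Estimating the two remaining intervals by Lemma \ref{neck}, we get
$$\|u_m\|\leq\|(Tu)_m\|+C\Lambda^{-1/2}\bigl(\|u_m\|+\|f_m\|\bigr).$$
Since $Tu=u$ outside $[-4,4]\times S$, summation over $m$ gives $\|u\|^2\leq C\|Tu\|^2+C\Lambda^{-1}\|u\|^2$. For large $\Lambda$ this implies (2).
\end{proof}

\subsection{Main result}
\begin{thm}\label{main}
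Let $M$ be a closed connected manifold of dimension $n\geq2$ and let $\omega$ be a convergent weight. There exist smooth metrics $g_+$ and $g_-$ on $M$ which have the same heat invariants, are not isospectral, and whose eigenvalues satisfy
$$|\lambda^+_j-\lambda^-_j|\leq C\exp\Bigl(-\omega\bigl(\sqrt{\lambda^+_j}\,\bigr)\Bigr)\qquad(j\geq0).$$
\end{thm}
\begin{proof}
Choose the ripple as in Lemma \ref{different}. In view of Lemma \ref{basic}, only the estimate remains to be proved.

Put $\eta(\lambda)=\exp\bigl(-\frac32\omega(\sqrt\lambda)\bigr)$ and let $\Sigma$ be the union of the two spectra. Join two consecutive points $\lambda<\lambda'$ of $\Sigma$ if $\lambda'-\lambda\leq\eta(\lambda)$. This divides $\Sigma$ into clusters. By Weyl's law $\Sigma$ has $O(\Lambda^{n/2})$ points in $[\Lambda,\Lambda+1]$, and $\Lambda^{n/2}\eta(\Lambda)\to0$. Hence a chain of joined points which starts at a large $\Lambda$ cannot reach $\Lambda+1$. In particular every cluster is finite.

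Let $I=[\Lambda,\Lambda']$ be the convex hull of a cluster, with $\Lambda$ large. Then $I\subseteq[\Lambda,\Lambda+1]$. By \eqref{concave} we have $\omega(\sqrt{\Lambda+1})\leq\omega(\sqrt\Lambda)+\omega(1)$, so
\begin{equation}\label{width}
\Lambda'-\Lambda\leq C\Lambda^{n/2}\eta(\Lambda)\leq Ce^{-\omega(\sqrt{\Lambda+1})}.
\end{equation}
Moreover, the distance from $I$ to the rest of $\Sigma$ is at least $\eta(\Lambda+1)\geq C^{-1}\eta(\Lambda)$.

We claim that $\Delta_+$ and $\Delta_-$ have the same number of eigenvalues in $I$. Let $u^1,\ldots,u^r$ be orthonormal eigenfunctions corresponding to all the eigenvalues of $\Delta_+$ in $I$. Let $P$ be the spectral projection of $\Delta_-$ attached to $I$. By the first part of Lemma \ref{transplant} and the spectral theorem,
$$\|(1-P)Tu^i\|\leq C\eta(\Lambda)^{-1}e^{-2\omega(\sqrt\Lambda)}=Ce^{-\omega(\sqrt\Lambda)/2}.$$
Let $u$ be in the span of the $u^i$. Since $r=O(\Lambda^{n/2})$, the Cauchy--Schwarz inequality and the second part of Lemma \ref{transplant} give
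$$\|(1-P)Tu\|\leq C\Lambda^{n/4}e^{-\omega(\sqrt\Lambda)/2}\|u\|\leq\half\|Tu\|,$$
provided that $\Lambda$ is large. As $T$ is injective, so is $PT$ on this span. Thus the rank of $P$ is at least $r$. Interchanging the two metrics proves the claim.

The claim holds for all but finitely many clusters. Hence there is an integer $s$ such that $\lambda^+_j$ and $\lambda^-_{j+s}$ lie in the same cluster for all large $j$. By \eqref{width},
\begin{equation}\label{shifted}
|\lambda^+_j-\lambda^-_{j+s}|\leq C\exp\Bigl(-\omega\bigl(\sqrt{\lambda^+_j}\,\bigr)\Bigr)
\end{equation}
for these $j$. The right hand side is summable, and therefore
$$\lim_{t\to0^+}\Bigl(\sum_je^{-t\lambda^-_j}-\sum_je^{-t\lambda^+_j}\Bigr)=s.$$
Since the heat invariants agree, \eqref{heat} shows that $s=0$. After enlarging $C$, \eqref{shifted} holds for all $j$.
\end{proof}

\begin{cor}\label{wave}
Every closed connected manifold of dimension at least two carries two smooth metrics which satisfy \eqref{question} and are not isospectral.
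\end{cor}
\begin{proof}
Apply Theorem \ref{main} with $\omega(t)=\sqrt t$ and put $\nu^\pm_j=(\lambda^\pm_j)^{1/2}$. By Weyl's law, $|\nu^+_j-\nu^-_j|$ decreases faster than any power of $j$. For $t$ in a bounded set, the $p$-th derivative of $e^{-it\nu^+_j}-e^{-it\nu^-_j}$ is $O\bigl((1+\nu^+_j)^p|\nu^+_j-\nu^-_j|\bigr)$. Hence the sum over $j$ converges locally uniformly together with all its derivatives.
\end{proof}

Note: If $M$ is a sphere then $g_0$, and with it $g_\pm$, may be taken rotationally symmetric. Thus the wave invariants do not determine the spectrum even among smooth metrics of revolution on $S^2$. This should be compared with \cite{Z1}, where they are shown to determine the metric within a class of analytic surfaces of revolution. Our metrics are not analytic.

\section{Divergent weights}\label{sharp}
We shall use the Denjoy--Carleman theorem in the following form, see Theorem 19.11 of \cite{Ru}. Let $1=K_0,K_1,K_2,\ldots$ be a logarithmically convex sequence of positive numbers and put $\tau(r)=\sup_pr^p/K_p$. Suppose that
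$$\int_1^\infty\frac{\log\tau(r)}{r^2}\,dr=\infty.$$
If $E\in C^\infty(\R)$ satisfies $\sup|E^{(p)}|\leq C^{p+1}K_p$ and $E^{(p)}(0)=0$ for all $p\geq0$, then $E=0$.

\begin{thm}\label{rigid}
Let $\omega$ be a divergent weight and let $(M,g)$ and $(M',g')$ be closed connected Riemannian manifolds which are $\omega$-close. If the dimension of $M$ is odd, or if the two manifolds have the same heat invariants, then they are isospectral.
\end{thm}
\begin{proof}
By Weyl's law the two manifolds have the same dimension. By \eqref{close} the function $\sum_j(e^{-t\lambda_j}-e^{-t\lambda'_j})$ is smooth on $[0,\infty)$ and may be differentiated term by term. By \eqref{heat} its expansion at $0$ vanishes if the heat invariants agree, and it contains no integral powers of $t$ if the dimension is odd. In both cases its Taylor series at $0$ is zero, that is,
\begin{equation}\label{moments}
\sum_j\bigl(\lambda_j^p-(\lambda'_j)^p\bigr)=0\qquad(p\geq1).
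\end{equation}
Put $\nu_j=\lambda_j^{1/2}$ and $\nu'_j=(\lambda'_j)^{1/2}$. Define
$$\sigma(\nu)=\#\{j\mid\nu_j\leq\nu\}-\#\{j\mid\nu'_j\leq\nu\},\qquad K_p=\sup_{\nu\geq1}\nu^pe^{-(\omega(\nu)-\omega(1))/2}.$$
The sequence $K_p$ is logarithmically convex and $K_p\geq K_0=1$. If $\nu_j\geq1$ then $|\nu_j-\nu'_j|\leq Ce^{-\omega(\nu_j)}$ and $\nu'_j\leq C\nu_j$. Also, $\sum_je^{-\omega(\nu_j)/2}$ converges. Hence
$$\int_0^\infty|\sigma(\nu)|\nu^p\,d\nu\leq\sum_j|\nu_j-\nu'_j|\max(\nu_j,\nu'_j)^p\leq C^{p+1}K_p.$$
It follows that
$$E(t)=\int_0^\infty\sigma(\nu)\sin(t\nu)\,d\nu$$
is smooth and that $\sup|E^{(p)}|\leq C^{p+1}K_p$. Its derivatives of even order vanish at $0$ since $E$ is odd. Those of odd order vanish at $0$ by \eqref{moments}, because
$$\int_0^\infty\sigma(\nu)\nu^{2p-1}\,d\nu=\frac1{2p}\sum_j\bigl((\lambda'_j)^p-\lambda_j^p\bigr).$$

It remains to estimate $\tau$. Given $r\geq1$, let $\theta\geq0$ be the right derivative of the convex function $s\mapsto\omega(e^s)/2$ at $s=\log r$. Then $\nu^\theta e^{-\omega(\nu)/2}$ attains its maximum at $\nu=r$. For $p=\lfloor\theta\rfloor$ we get $K_p\leq r^\theta e^{-(\omega(r)-\omega(1))/2}$, and so
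$$\log\tau(r)\geq\tfrac12\bigl(\omega(r)-\omega(1)\bigr)-\log r.$$
Since $\omega$ is divergent, the Denjoy--Carleman theorem gives $E=0$. Hence $\sigma$ vanishes almost everywhere. Being right continuous, it vanishes everywhere.
\end{proof}

We do not know whether the assumption on the heat invariants can be removed in even dimension. Theorems \ref{main} and \ref{rigid} together give the following.

\begin{cor}
Let $M$ be a closed connected manifold of dimension $n\geq2$ and let $\omega$ be a weight. Then $M$ carries two $\omega$-close metrics with the same heat invariants and different spectra if and only if $\omega$ is convergent. If $n$ is odd, the same equivalence holds without the condition on the heat invariants.
\end{cor}

\end{document}
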